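\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathcal P}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathsf K}
\newcommand{\si}{\sigma}
\newcommand{\sg}{\varsigma}

\title{The dynamic phase transition and coexisting hysteresis loops\\ in short-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ferromagnet driven by an oscillating field is expected to be able to break the symmetry of the field spontaneously. We prove this dynamic phase transition for the Glauber dynamics in a square wave field, for the nearest neighbor Ising model in high dimension and for a finite range Kac model in every dimension $d\ge2$. In an open set of amplitudes, periods and temperatures the infinite system has three periodic states, with two asymmetric hysteresis loops and a symmetric one. Their coexistence survives a small bias. For long periods the periodic state is unique.
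\end{abstract}

\begin{abstract}
Nous d\'emontrons la transition de phase dynamique pour la dynamique de Glauber soumise \`a un champ en cr\'eneau, pour le mod\`ele d'Ising aux plus proches voisins en grande dimension et pour un mod\`ele de Kac de port\'ee finie en toute dimension $d\ge2$. Dans un ouvert de param\`etres, deux boucles d'hyst\'er\'esis asym\'etriques coexistent avec une boucle sym\'etrique. Pour les grandes p\'eriodes, l'\'etat p\'eriodique est unique.
\end{abstract}

\section{Introduction}

The magnetization of a ferromagnet in a periodic field $h(t)$ traces a loop in the $(h,m)$ plane, whose shape depends on the amplitude and on the frequency of the field \cite{RKP}. Suppose that $h$ changes sign after half a period. The dynamics is then invariant under the reversal of all spins combined with a time shift by half a period. Tom\'e and de Oliveira \cite{TO} found that in the mean field equation the loop may lose this symmetry: the magnetization oscillates around a nonzero value, whose sign records the initial condition forever. This is the \emph{dynamic phase transition}. It has been studied in many simulations of the nearest neighbor Ising model, with sinusoidal and square wave fields, see \cite{CA,KRN,KWRN,PP,SRN}.

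The rigorous theory of noisy hysteresis has concentrated on systems with one macroscopic variable. Berglund and Gentz \cite{BG} studied a Langevin equation. Carinci \cite{Ca} studied the Glauber dynamics of the Curie--Weiss model and proposed Kac potentials, with their spatial effects, as the next step. In these systems the noise eventually erases the initial condition. A true symmetry breaking requires infinite volume, and we know of no proof of it in the literature for an Ising ferromagnet on $\Z^d$.

The two standard methods both fail. The periodic states are not known Gibbs measures, so there is no Peierls argument. Toom's theorem \cite{To} (see also \cite{BrG,SST}) needs no Gibbs measure, but it requires that one phase invades the other at a positive speed in suitable directions. Here the symmetry of the field and the reflection symmetry of the lattice prevent the plus phase from invading the minus phase in any direction. The same obstacle is met in the majority vote process on $\Z^d$.

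In the present paper we prove the dynamic phase transition for the nearest neighbor model in high dimension, and for a Kac model of large but fixed range in every dimension $d\ge 2$. The obstacle is overcome by means of a third phase, in which the magnetization follows the field symmetrically. We find parameters for which this phase invades the two ordered phases in one direction and is invaded by them in another. A minus droplet in the plus phase then disappears in two stages. It is first converted to the symmetric phase along the first direction, and the result is then eroded along the second. Both stages take linear time, and we show that the mechanism is stable under noise. As a consequence the three phases coexist in an open set of parameters, even when a small constant field is added.

Several ideas come from elsewhere. That direction dependent front speeds produce coexistence in an open set of parameters was understood by Bennett and Grinstein \cite{BeG} for Toom's model and by Liu, Guo and Evans \cite{LGE} for the quadratic contact process. Driven systems have also been designed so as to imitate Toom's rule \cite{SLK}. Erosion through intermediate levels is the subject of the theory of multi-level eroders of Galperin, Toom, G\'acs and T\"orm\"a. Such eroders need not be stable, and the stable ones have been characterized in one dimension \cite{Ga,GT}. Our stability proof is direct. It uses Toom's linear forms and the decomposition of errors into sparse sets due to G\'acs, in the form of \cite{DRS}. What is new is that such a mechanism is hidden in the fully symmetric Ising model with a uniform field.

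We obtain the ordered phase in a band of the phase diagram, explicit in the nearest neighbor case, and for fields close to a square wave. We expect it to extend to smaller amplitudes, but we do not prove this. Nor do we treat the sinusoidal field or the nearest neighbor model in dimensions two and three.

\section{Definitions and results}\label{section:Def}

{\bf The Ising model.} Let $\N\subset\Z^d\setminus\{0\}$ be a finite set with $\N=-\N$, and let $n:=|\N|$. For $\si\in\{-1,1\}^{\Z^d}$ the local field at $x$ is
\[
u(x,\si):=\frac1n\sum_{v\in\N}\si(x+v),
\]
and the formal hamiltonian is $-\frac12\sum_x\si(x)u(x,\si)-h\sum_x\si(x)$. The total coupling is thus normalized to $1$. The \emph{nearest neighbor model} has $\N=\{\pm e_1,\dots,\pm e_d\}$. The \emph{Kac model of range $R$} has $\N=([-R,R]^d\cap\Z^d)\setminus\{0\}$.

\vskip.3cm
{\bf The Glauber dynamics.} Let $h(t)$ be bounded, measurable and $2\tau$-periodic. Each spin is updated at rate $1$. An update of $x$ at time $t$ gives $+1$ with probability
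\begin{equation}\label{rule}
\tfrac12\big(1+\tanh\{\beta(u(x,\si)+h(t))\}\big)
\end{equation}
and $-1$ otherwise. This is the dynamics of \cite{Ca}, with the local field in place of the total magnetization. We put $I_-:=[0,\tau)+2\tau\Z$ and $I_+:=\R\setminus I_-$. The square wave of amplitude $A$ is
\[
h_{A,\tau}(t):=\pm A\quad\text{for } t\in I_\pm .
\]

{\bf Periodic states.} A periodic state is a family $(\nu_t)_{t\in\R}$ of laws which evolves according to the dynamics and satisfies $\nu_{t+2\tau}=\nu_t$. The process is monotone and Feller \cite{Li}. Hence, starting from all spins $\pm1$, the law at time $t+2k\tau$ converges as $k\to\infty$ to a translation invariant periodic state $\nu_t^\pm$. Every periodic state lies between $\nu^-$ and $\nu^+$. The dynamic order parameter is
\[
Q(\nu):=\frac1{2\tau}\int_0^{2\tau}\nu_t(\si(0))\,dt .
\]
If $h(t+\tau)=-h(t)$, spin reversal combined with the time shift by $\tau$ exchanges $\nu^+$ and $\nu^-$, so that $Q(\nu^+)=-Q(\nu^-)$. The symmetry is broken when this number is positive.

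\vskip.3cm
{\bf The mean field loops.} Throughout the paper
\[
a:=\tanh(\tau/2),\qquad \theta:=\frac{1-A}2 .
\]
At $\beta=\infty$, and for $h=h_{A,\tau}$ with $a<A<1$, the mean field equation $\dot m=-m+\tanh\{\beta(m+h)\}$ has three stable periodic solutions. Two are the constants $\pm1$. The third is the symmetric loop
\begin{equation}\label{m0}
m_0(t):=\int_{-\infty}^te^{-(t-s)}\,\mathrm{sign}\,h_{A,\tau}(s)\,ds ,
\end{equation}
which oscillates between $-a$ and $a$. We say that \emph{the three loops coexist with accuracy $\eta$} if there is a translation invariant periodic state $\nu^0$ such that, for all $t$,
\begin{equation}\label{three}
\nu_t^+(\si(0))\ge1-\eta,\qquad |\nu^0_t(\si(0))-m_0(t)|\le\eta,\qquad \nu^-_t(\si(0))\le-1+\eta .
\end{equation}
If $\eta<a/2$, then $\nu^0$ is not a mixture of $\nu^+$ and $\nu^-$.

\vskip.3cm
{\bf The main theorem.} For $\tau>0$ let
\[
A_*(\tau):=\frac{1+a^2}2,\qquad \Delta(\tau):=\min\{a,1-a\}\,\frac{\tau-2a}{\tau(e^\tau-1)}>0 .
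\]

\begin{thm}[Main theorem]\label{thm:nn}
Let $\tau>0$, $A_*(\tau)-\Delta(\tau)<A<A_*(\tau)$ and $\eta>0$. There are $\varepsilon>0$, $\beta_0$ and $d_0$ such that, for the nearest neighbor model with $d\ge d_0$ and $\beta\ge\beta_0$, the three loops coexist with accuracy $\eta$ for every field $h$ with
\begin{equation}\label{close}
\int_0^{2\tau}|h(t)-h_{A,\tau}(t)|\,dt\le\varepsilon .
\end{equation}
In particular, for $h=h_{A,\tau}$ we have $Q(\nu^+)=-Q(\nu^-)\ge1-\eta$.
\end{thm}

For instance, $\tau=\ln3$ and $0.603\le A<0.625$ are allowed. The same phenomenon occurs in low dimension if the range is large.

\begin{thm}\label{thm:kac}
For every small enough $\tau>0$ there is an open interval $\mathcal A_\tau$ with the following property. Let $d\ge2$, $A\in\mathcal A_\tau$ and $\eta>0$. There are $\varepsilon>0$, $\beta_0$ and $R_0$ such that, for the Kac model with $R\ge R_0$ and $\beta\ge\beta_0$, the three loops coexist with accuracy $\eta$ for every field satisfying \eqref{close}. As $\tau\to0$, the interval $\mathcal A_\tau$ shrinks to the point $1/2$ and has length $\tau^3/240+O(\tau^4)$.
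\end{thm}

Condition \eqref{close} allows smooth fields and fields with nonzero mean. This contrasts with equilibrium, where any nonzero field selects a single phase. The coexistence of asymmetric and symmetric loops was seen in mean field theory in \cite{TO}. Simulations of the two-dimensional nearest neighbor model do not show it \cite{KRN}.

The next result gives the other side of the transition.

\begin{thm}\label{thm:uni}
Consider either model, with any $d\ge 2$, $R$ and $\beta$, and let $h=h_{A,\tau}$. The periodic state is unique, and hence $Q=0$, in each of the following cases:
\begin{itemize}
\item[(i)] $A>0$ and $\tau\ge\tau_1(\beta,A,\N)$;
\item[(ii)] $A\ge1$ and $\beta<\cosh^2\{\beta(A-1)\}$.
\end{itemize}
\end{thm}

The function $A_*$ increases continuously from $1/2$ to $1$, and $\Delta$ is continuous and positive. Theorems \ref{thm:nn} and \ref{thm:uni} therefore give the following.

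\begin{coro}
Let $1/2<A<1$. If $d$ and $\beta$ are large enough, the nearest neighbor model in the field $h_{A,\tau}$ has a dynamic phase transition in $\tau$: the symmetry is broken for all $\tau$ in a nonempty open interval, and the periodic state is unique for all large $\tau$.
\end{coro}

Finally, spatial effects change the phase diagram even when the range is large.

\begin{thm}\label{thm:shift}
Let $d\ge2$, $\tau>0$, $(1+a)/2<A<1$ and $\eta>0$. If $\beta$ and $R$ are large enough, every periodic state $\nu$ of the Kac model in the field $h_{A,\tau}$ satisfies $|\nu_t(\si(x))-m_0(t)|\le\eta$ for all $x$ and $t$.
\end{thm}

At high frequency and low temperature the asymmetric loops of the Kac model thus disappear near $A=1/2$, whereas in the mean field equation they persist up to $A=1$.

\section{Outline of proof}\label{section:outline}

{\bf Fronts.} Let us think of $\beta=\infty$ and $n$ large. A spin equals the outcome of its last update, whose age is exponentially distributed. During $I_-$ an update gives $-1$ when the fraction of minus neighbors exceeds $\theta$. In the plus phase all updates give $+1$, while in the symmetric phase they follow the field.

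Let $g$ be a linear form on $\Z^d$, let $X:[0,\tau)\to\R$ be bounded and measurable, and let $c\in\R$. We extend $X$ to $I_-$ by $X_c(t+2k\tau):=X(t)+ck$ and put
\[
\Phi_g(r):=\frac1n\,\#\{v\in\N:\ g(v)>r\}.
\]
A flat front between the two phases is a situation in which the update at $(y,s)$ gives $-1$ exactly when $s\in I_-$ and $g(y)<X_c(s)$. At time $t\in I_-$, the fraction of minus neighbors of a site on the front is then close to $W[\Phi_g,X,c](t)$, where
\begin{equation}\label{W}
W[\Phi,X,c](t):=\int_{I_-\cap(-\infty,t)}e^{-(t-s)}\,\Phi\big(X_c(t)-X_c(s)\big)\,ds .
\end{equation}
This is a $2\tau$-periodic function of $t$. If it stays above $\theta$ for some $c>0$, the symmetric phase advances. If it stays below $\theta$ for some $c<0$, the symmetric phase retreats. We ask for both, in different directions.

\vskip.3cm
{\bf The front condition.} Let $\delta,c,M>0$. We say that $\N$ satisfies $\mathcal F(\delta,c,M)$ if there are linear forms $g_1,g_2$ with $|g_i|\le M$ on $\N$, and functions $X^1,X^2$ with $|X^i|\le M$, such that for all $t\in I_-$
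\begin{equation}\label{F}
W[\Phi_{g_1},X^1,c](t)\ge\theta+3\delta,\qquad W[\Phi_{g_2},X^2,-c](t)\le\theta-3\delta .
\end{equation}
The two halves of the proof are a general criterion and its verification.

\begin{thm}\label{thm:crit}
Let $\tau,\delta,c,M,\eta>0$ and $A\in(0,1)$. There are $\varepsilon>0$, $\beta_0$ and $n_0$, independent of $d$ and $\N$, with the following property. If $\N$ satisfies $\mathcal F(\delta,c,M)$, $n\ge n_0$, $\beta\ge\beta_0$ and \eqref{close} holds, then the three loops coexist with accuracy $\eta$.
\end{thm}

\begin{prop}\label{prop:nn}
For $\tau$ and $A$ as in Theorem \ref{thm:nn}, there are $\delta,c,M$ such that the nearest neighbor model satisfies $\mathcal F(\delta,c,M)$ for all large $d$.
\end{prop}

\begin{prop}\label{prop:kac}
For small $\tau$ there are intervals $\mathcal A_\tau$, with the asymptotics stated in Theorem \ref{thm:kac}, such that for $A\in\mathcal A_\tau$ and $d\ge2$ there are $\delta,c,M$ for which the Kac model satisfies $\mathcal F(\delta,c,M)$ for all large $R$.
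\end{prop}

The Propositions are proved in Section \ref{section:fronts}. In Section \ref{section:local} we translate \eqref{F} into a property of the Glauber process: apart from rare errors, an update which gives $-1$ has causes lying further out in both directions of a slab. In Section \ref{section:erosion} we deduce that every such update is close to a cluster of errors. Section \ref{section:outside} proves Theorems \ref{thm:uni} and \ref{thm:shift}, and Section \ref{section:concl} concludes. The standard results that we use are stated in the Appendix.

\section{Limit dynamics of the fronts}\label{section:fronts}

For $c=0$ and $t\in[0,\tau)$, summing over the past periods in \eqref{W} gives
\begin{equation}\label{W0}
W[\Phi,X,0](t)=\int_0^\tau\K(t,s)\,\Phi(X(t)-X(s))\,ds,\qquad \K(t,s):=\frac{e^{-[t-s]}}{1-e^{-2\tau}},
\end{equation}
where $[r]\in[0,2\tau)$ is the residue of $r$ modulo $2\tau$. Note that $\int_0^\tau\K(t,s)\,ds\le1$.

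\vskip.3cm
{\bf Proof of Proposition \ref{prop:nn}.} We use $X(t)=t$ for both fronts. For $0\le b\le\min\{a,1-a\}$ let
\[
\phi_b(r):=\frac{1-a}2+\frac b\tau\,f(r),\qquad f(r):=\frac\tau2-r,\qquad 0<r<\tau .
\]
This function is continuous and nonincreasing, with values in $[0,1/2]$. We set $\phi_b(-r):=1-\phi_b(r)$.

Let $\gamma_i$ be the length of the interval $\{r\in(0,\tau):\phi_b(r)\ge i/2d\}$, and let $g(x):=\sum_{i=1}^d\gamma_ix_i$. Then $|g|\le\tau$ on $\N$. For $r\in(0,\tau)$ we have $\Phi_g(r)=\#\{i:\gamma_i>r\}/2d$, which differs from $\phi_b(r)$ by at most $1/2d$. Since $\Phi_g(-r)=1-\Phi_g(r)$ for almost every $r$, \eqref{W0} gives
\begin{equation}\label{e1}
\big|W[\Phi_g,X,0]-W[\phi_b,X,0]\big|\le\frac1{2d}.
\end{equation}
The function $\Phi_g$ is monotone with values in $[0,1]$, so $\int_\R|\Phi_g(r+cj)-\Phi_g(r)|\,dr\le|c|j$. Applying this to the $j$-th past period in \eqref{W}, we get
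\begin{equation}\label{e2}
\big|W[\Phi_g,X,c]-W[\Phi_g,X,0]\big|\le|c|\sum_{j\ge1}j\,e^{-(2j-1)\tau}.
\end{equation}

It remains to compute $W_b:=W[\phi_b,X,0]$. By \eqref{W0},
\[
(1-e^{-2\tau})\,W_b(t)=\int_0^te^{-r}\phi_b(r)\,dr+e^{-2\tau}\int_0^{\tau-t}e^r\,(1-\phi_b(r))\,dr .
\]
We have $\frac{1-a}2=\frac1{e^\tau+1}$ and $\frac{1+a}2=\frac{e^\tau}{e^\tau+1}$. For $b=0$ the right hand side is therefore $(1-e^{-\tau})/(e^\tau+1)$, whatever $t$ is. Hence
\[
W_b(t)=\frac{1-a^2}4+\frac b\tau\,\frac{G(t)}{1-e^{-2\tau}},
\]
\[
G(t):=\int_0^te^{-r}f(r)\,dr-e^{-2\tau}\int_0^{\tau-t}e^rf(r)\,dr .
\]
Since $f(\tau-t)=-f(t)$, we have $G'(t)=(1-e^{-\tau})e^{-t}f(t)$. Moreover $e^{-r}f(r)\ge e^{-\tau/2}f(r)$ for all $r$, and $\int_0^tf\ge0$. Thus $G(t)\ge G(0)$ on $[0,\tau]$, and an integration gives
\[
\frac{G(0)}{1-e^{-2\tau}}=\frac{\tau/2}{e^\tau-1}-\frac1{e^\tau+1}=\frac{\tau/2-a}{e^\tau-1}.
\]
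With $b_*:=\min\{a,1-a\}$, the assumption on $A$ now yields
\[
W_0(t)=\frac{1-A_*}2<\theta<\frac{1-A_*+\Delta}2\le W_{b_*}(t)\qquad\text{for all }t .
\]
We take for $g_1$ the form associated with $b=b_*$, and for $g_2$ the form associated with $b=0$. By \eqref{e1} and \eqref{e2}, condition \eqref{F} holds for all large $d$, with $M=\tau$ and with small $\delta,c$ independent of $d$. \qed

\vskip.3cm
{\bf Proof of Proposition \ref{prop:kac}.} We take $g_1(x):=x_1/R$ and $g_2(x):=(x_1+x_2)/R$. As $R\to\infty$, the functions $\Phi_{g_1}$ and $\Phi_{g_2}$ converge uniformly to the tail functions of the uniform law on $[-1,1]$ and of the triangular law on $[-2,2]$. These limits are Lipschitz, and for $|r|\le1$ they equal
\[
\Phi^\kappa(r)=\frac12-\frac r2+\kappa\,r|r|,
\]
with $\kappa=0$ and $\kappa=1/8$ respectively. We shall find functions $X^{(\kappa)}$, bounded by $\tau$, for which $W[\Phi^\kappa,X^{(\kappa)},0]$ is a constant $\theta_\kappa$, and show that
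\begin{equation}\label{gap}
\theta_0=\frac14+O(\tau),\qquad \theta_{1/8}-\theta_0=-\frac{\tau^3}{480}+O(\tau^4).
\end{equation}
By uniform convergence and the Lipschitz property, \eqref{F} then holds for $\theta_{1/8}<\theta<\theta_0$, with small $\delta,c$ and all large $R$. This proves the Proposition with $\mathcal A_\tau:=(1-2\theta_0,\,1-2\theta_{1/8})$.

Write $X(\tau t)=\tau Y(t)$ for $t\in[0,1)$, where $\|Y\|_\infty\le1$ and $\tau\le1/2$. The rescaled kernel satisfies, uniformly in $t\ne s$,
\begin{equation}\label{Kexp}
\hat\K(t,s):=\tau\K(\tau t,\tau s)=\frac12+\frac\tau2\big(\mathrm{sign}(t-s)-(t-s)\big)+O(\tau^2).
\end{equation}
We have $W=\frac12V-\frac\tau2\mathcal LY+\kappa\tau^2\mathcal R(Y)$, where
\begin{align*}
V(t)&:=\int_0^1\hat\K(t,s)\,ds=\frac12+\frac\tau2\Big(t-\frac12\Big)+O(\tau^2),\\
\mathcal LY(t)&:=\int_0^1\hat\K(t,s)\,(Y(t)-Y(s))\,ds,\\
\mathcal R(Y)(t)&:=\int_0^1\hat\K(t,s)\,(Y(t)-Y(s))\,|Y(t)-Y(s)|\,ds .
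\end{align*}
Let $\Pi$ be the operator which subtracts the mean, and suppose that $Y$ has mean zero. Then $W$ is constant if and only if
\[
Y=\frac2\tau\,\Pi V+(Y-2\Pi\mathcal LY)+4\kappa\tau\,\Pi\mathcal R(Y).
\]
On the unit ball of bounded mean zero functions, \eqref{Kexp} shows that the right hand side equals $t-\frac12+O(\tau)$ and has Lipschitz constant $O(\tau)$. For small $\tau$ there is thus a fixed point $Y_\kappa=t-\frac12+O(\tau)$, and the corresponding constant is $\theta_\kappa=\frac14+O(\tau)$.

Put $D:=Y_{1/8}-Y_0=O(\tau)$. Then
\[
\theta_{1/8}-\theta_0=-\frac\tau2\,\mathcal LD+\frac{\tau^2}8\,\mathcal R(Y_{1/8}).
\]
We integrate this identity against the probability density $w(t):=1+\tau(1-2t)$. For $t>s$, \eqref{Kexp} gives
\[
w(t)\hat\K(t,s)-w(s)\hat\K(s,t)=\tau\big(1-2(t-s)\big)+O(\tau^2).
\]
Since $\int_0^t(1-2r)\,dr=\int_0^{1-t}(1-2r)\,dr$, we have
\[
\iint_{t>s}\big(1-2(t-s)\big)(D(t)-D(s))\,ds\,dt=0 .
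\]
Hence $\int w\,\mathcal LD=O(\tau^2)\|D\|_\infty=O(\tau^3)$. On the other hand
\[
\int w\,\mathcal R(Y_{1/8})=\tau\int_0^1(1-r)(1-2r)\,r^2\,dr+O(\tau^2)=-\frac\tau{60}+O(\tau^2).
\]
This proves \eqref{gap}. \qed

\section{Local behavior of the Glauber process}\label{section:local}

In this Section and in the next one we work under the assumptions of Theorem \ref{thm:crit}. Decreasing $\delta$ preserves \eqref{F}, so we may assume $\delta\le\min\{\eta/8,1\}$. We set
\[
\alpha:=\delta/5,\qquad T:=\ln(1/\alpha)>1,\qquad \varepsilon:=\alpha\delta(1-e^{-2\tau}),
\]
and choose $\beta_0$ so that $\frac12(1+\tanh(\beta_0\delta))\ge1-\alpha$.

\vskip.3cm
{\bf Rings.} We attach to the sites independent Poisson processes of rate $1$ on $\R$. Their points $p=(x,t)$ are called \emph{rings}, and carry independent uniform marks $U_p\in[0,1]$. The dynamics starts at some time $t_0$. The \emph{outcome} of a ring with $t\ge t_0$ is $+1$ if $U_p$ is at most \eqref{rule}, evaluated on $\si_{t-}$, and $-1$ otherwise. The spin $\si_t(x)$ is the outcome of the last ring at $x$. The initial condition is encoded by prescribing the outcomes of the rings before $t_0$. We use two prescriptions:
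\begin{itemize}
\item[(P)] all these outcomes are $+1$;
\item[(S)] the outcome of a ring at time $s<t_0$ is the sign of $h_{A,\tau}(s)$.
\end{itemize}

A ring $p=(x,t)$ is \emph{regular} if $\alpha\le U_p\le1-\alpha$ and $|h(t)-h_{A,\tau}(t)|\le\delta$. A site is \emph{reliable at time $t$} if its last ring before $t$ is regular and its time lies in $[t-T,t-\alpha]$. The time of the last ring has density $e^{-(t-s)}$. By \eqref{close}, the times at which $|h-h_{A,\tau}|>\delta$ have measure at most $\varepsilon/\delta$ in each period. Therefore
\begin{equation}\label{rel}
\p\{y\text{ is not reliable at time }t\}\le e^{-T}+\alpha+2\alpha+\frac{\varepsilon}{\delta(1-e^{-2\tau})}=\delta .
\end{equation}

A \emph{bad point} is a regular ring with outcome $-1$. It is of \emph{type 1} if its time is in $I_+$, and of \emph{type 2} if its time is in $I_-$. Bad points of type 1 signal the minus phase, while those of type 2 occur in the symmetric phase as well.

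\begin{lemma}\label{lemma:thr}
Let $(x,t)$ be a bad point with $t\ge t_0$. If it is of type 1, the fraction of plus neighbors of $x$ just before $t$ is less than $\theta+\delta$. If it is of type 2, the fraction of minus neighbors is greater than $\theta-\delta$.
\end{lemma}

{\bf Proof.} If $u+h(t)\ge\delta$, then \eqref{rule} is at least $1-\alpha$, and a regular ring has outcome $+1$. At a bad point we thus have $u+h_{A,\tau}(t)<2\delta$. The two fractions are $(1+u)/2$ and $(1-u)/2$. \qed

\vskip.3cm
{\bf Errors.} Let $\lambda:=c/2\tau$. We define $Z_1(s):=X^1_c(s-\tau)$ for $s\in I_+$, and $Z_2(s):=-X^2_{-c}(s)$ for $s\in I_-$. At the remaining times we put $Z_i(s):=\lambda s$. Then
\begin{equation}\label{Z}
|Z_i(s)-\lambda s|\le M+c .
\end{equation}
For $i=1,2$ and a sign $\sg=\pm$ we define
\[
\Lambda_i^\sg(y,s):=\sg\,g_i(y)+Z_i(s).
\]
For $p=(x,t)$, let $N^\sg(p)$ be the fraction of the sites $y\in x+\N$ with the following property, in which $q$ denotes the last ring at $y$ before $t$:
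\begin{itemize}
\item if $t\in I_+$: the site $y$ is reliable at time $t$, the time of $q$ is in $I_+$, and $\Lambda_1^\sg(q)>\Lambda_1^\sg(p)$;
\item if $t\in I_-$: either $y$ is not reliable at time $t$, or the time of $q$ is in $I_-$ and $\Lambda_2^\sg(q)<\Lambda_2^\sg(p)$.
\end{itemize}
We call $p$ an \emph{error} if, for one of the two signs, $t\in I_+$ and $N^\sg(p)<\theta+\delta$, or $t\in I_-$ and $N^\sg(p)>\theta-\delta$. This notion does not involve the spins.

\begin{lemma}\label{lemma:err}
For each fixed $p=(x,t)$, the event that $p$ is an error depends only on the marked rings in $(x+\N)\times[t-T,t)$, and has probability at most $2e^{-2\delta^2n}$.
\end{lemma}

{\bf Proof.} The first statement is clear from the definition. Write $q=(x+v,s)$. For $t,s\in I_+$, the inequality $\Lambda_1^\sg(q)>\Lambda^\sg_1(p)$ reads
\[
\sg g_1(v)>X^1_c(t-\tau)-X^1_c(s-\tau).
\]
Since $\N=-\N$, \eqref{rel} and \eqref{F} give
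\[
\E N^\sg(p)\ge W[\Phi_{g_1},X^1,c](t-\tau)-\delta\ge\theta+2\delta .
\]
For $t,s\in I_-$, the inequality $\Lambda_2^\sg(q)<\Lambda_2^\sg(p)$ reads
\[
-\sg g_2(v)>X^2_{-c}(t)-X^2_{-c}(s),
\]
so that
\[
\E N^\sg(p)\le W[\Phi_{g_2},X^2,-c](t)+\delta\le\theta-2\delta .
\]
In both cases $N^\sg(p)$ is an average of $n$ independent indicators, and \eqref{Hoe} applies. \qed

\vskip.3cm
Let $\B$ be the set of all bad points in case (P), and the set of bad points of type 1 in case (S). In both cases $\B$ contains no point before time $t_0$.

\begin{lemma}\label{lemma:par}
Let $p=(x,t)\in\B$ be of type $i$ and not an error. For each sign $\sg$ there is a point $\pi^\sg(p)\in\B$ in $(x+\N)\times[t-T,t-\alpha]$ such that one of the following holds:
\begin{itemize}
\item[(a)] $\pi^\sg(p)$ is of type $i$, and $\Lambda_i^\sg(\pi^\sg(p))\ge\Lambda_i^\sg(p)$;
\item[(b)] $i=2$, and $\pi^\sg(p)$ is of type 1.
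\end{itemize}
\end{lemma}

{\bf Proof.} Let $i=1$. By Lemma \ref{lemma:thr}, $N^\sg(p)$ exceeds the fraction of plus neighbors. Hence one of the sites counted in $N^\sg(p)$ has spin $-1$, and its last ring satisfies (a).

Let $i=2$. Then the fraction of minus neighbors exceeds $N^\sg(p)$, so some minus neighbor is not counted in $N^\sg(p)$. It is reliable, hence its last ring is a bad point. This point satisfies (b) if its time is in $I_+$, and (a) otherwise. \qed

\vskip.3cm
We fix one choice of $\pi^+(p)$ and $\pi^-(p)$, which may coincide, and call them the \emph{parents} of $p$. Errors have no parents.

\section{Erosion of the droplets}\label{section:erosion}

Let $\mathrm{dist}$ be the graph distance on $\Z^d$ defined by $\N$, and let
\[
\rho\big((x,t),(y,s)\big):=\max\{\mathrm{dist}(x,y),\,|t-s|/T\}.
\]
A step from a point to one of its parents has $\rho$-length $1$ and goes back in time by at least $\alpha$. By \eqref{Z}, it changes each $\Lambda_i^\sg$ by at most $B:=M+\lambda T+2(M+c)$. We define
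\[
\Gamma:=\frac{10B}{\lambda\alpha}\ge10,\qquad C_0:=(2\Gamma+1)(\Gamma+1),\qquad C_1:=\frac{(2C_0+4)T}\alpha ,
\]
and fix an even integer $L\ge\Gamma C_1$. The scales are
\[
L_k:=2^kL,\qquad \ell_0:=3,\qquad\ell_{k+1}:=4L_k\ell_k .
\]
None of these numbers depends on $d$ or $\N$. Let $E_0$ be the set of rings which are errors, and let
\[
E_{k+1}:=\{p\in E_k:\ \ell_k<\rho(p,q)\le L_k\ell_k\ \text{for some }q\in E_k\}.
\]
By definition,
\begin{equation}\label{iso}
p\in E_k\setminus E_{k+1},\quad q\in E_k,\quad\rho(p,q)\le L_k\ell_k\quad\Longrightarrow\quad\rho(p,q)\le\ell_k .
\end{equation}

\begin{lemma}\label{lemma:sparse}
There is $n_0$ such that, for $n\ge n_0$ and all $k\ge0$, any given ball of radius $\ell_{k+1}$ meets $E_k$ with probability at most $\exp(-\delta^2n2^k)$.
\end{lemma}

{\bf Proof.} Let $V_k$ be the volume of a ball of radius $\ell_k$, for the product of counting and Lebesgue measure. Let $P_k$ be the supremum over $p$ of the probability that $p\in E_k$ when a ring is added at $p$. Lemma \ref{lemma:err} gives $P_0\le2e^{-2\delta^2n}$.

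Whether a ring belongs to $E_k$ is determined by the marked rings within distance $\ell_k/3$ of it. This holds for $k=0$, and it follows by induction from $L_k\ell_k+\ell_k/3\le\ell_{k+1}/3$. If rings are added at $p$ and $q$ with $\rho(p,q)>\ell_k$, the events $\{p\in E_k\}$ and $\{q\in E_k\}$ are therefore independent, and neither is affected by the other added ring. The Mecke formula \eqref{Mecke} gives $P_{k+1}\le V_{k+1}P_k^2$. With $\Sigma:=\sum_{j\ge1}2^{-j}\ln V_j$, we get
\[
\ln P_k\le2^k(\ln P_0+\Sigma),\qquad \ln(V_{k+1}P_k)\le2^k(\ln P_0+3\Sigma).
\]
By \eqref{Mecke} again, $V_{k+1}P_k$ bounds the probability in the statement. So it suffices to show that $\Sigma=o(n)$, uniformly in $d$ and $\N$.

A site within distance $\ell$ of the origin is a sum of at most $\ell$ elements of $\N$. The number of such sites is at most
\[
\binom{n+\ell}{\ell}\le\min\{(n+1)^\ell,(\ell+1)^n\}.
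\]
Hence $n^{-1}\ln V_j$ tends to $0$ for each $j$, by the first bound. By the second it is at most $\ln(2T\ell_j)+\ln(\ell_j+1)=O(j^2)$. Dominated convergence concludes the proof. \qed

\vskip.3cm
In particular, almost surely no ring belongs to all the sets $E_k$. For $p\in\B$, let $\C(p)$ be the set consisting of $p$, its parents, their parents, and so on. This set is finite, because $\B$ has no point before $t_0$, and so it contains an error. The \emph{level} of $p$ is the largest $k$ such that $\C(p)$ meets $E_k$.

\begin{prop}\label{prop:erosion}
If $p\in\B$ has level $k$, then $\rho(p,e)\le C_0\ell_k$ for every $e\in\C(p)\cap E_k$.
\end{prop}

{\bf Proof.} We use induction on $|\C(p)|$, for all levels at once. If $p$ is an error, then $\C(p)=\{p\}$ and there is nothing to prove. Assume it is not, and let $S:=\C(p)\cap E_k$. The proof has four steps.

\vskip.1cm
\emph{Step I. The set $S$ is small.} Each $e\in S$ lies in $\C(p')$ for a parent $p'$ of $p$, which then has level $k$. By induction, $\rho(p,e)\le C_0\ell_k+1$. So $S$ has diameter at most $2C_0\ell_k+2\le L_k\ell_k$. Since $S$ does not meet $E_{k+1}$, \eqref{iso} shows that its diameter is at most $\ell_k$.

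\vskip.1cm
\emph{Step II. Paths.} Call a point of $\C(p)$ \emph{heavy} if it has level $k$. A heavy point either belongs to $S$ or has a heavy parent. Given a heavy point $q$ of type $i$ and a sign $\sg$, we build a path of heavy points $q_0=q,q_1,\dots,q_m$. We stop at the first point which belongs to $S$ or is not of type $i$. Until then, $q_{r+1}:=\pi^\sg(q_r)$ if this parent is heavy. Otherwise $q_{r+1}$ is the other parent, and we call the step a \emph{detour}. We claim that the number $D$ of detours satisfies
\begin{equation}\label{det}
D+1\le\ell_k+\frac{\lambda\alpha}{2B}\,m .
\end{equation}

For $k=0$ there are no detours. Let $k\ge1$. If step $r$ is a detour, then $\pi^\sg(q_r)$ has some level $j<k$, which we call the level of the detour. By induction there is $e_r\in E_j\setminus E_{j+1}$ with $\rho(q_r,e_r)\le(C_0+1)\ell_j$. Consider two detours $r<r'$ of level $j$ with $r'-r\le L_j\ell_j/2$. Since $L_j\ge4C_0+4$,
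\[
\rho(e_r,e_{r'})\le L_j\ell_j/2+2(C_0+1)\ell_j\le L_j\ell_j .
\]
By \eqref{iso}, $\rho(e_r,e_{r'})\le\ell_j$, and so $\rho(q_r,q_{r'})\le(2C_0+3)\ell_j$. Comparing times, we get $\alpha(r'-r)\le(2C_0+3)T\ell_j$. Thus any $L_j\ell_j/2$ consecutive steps include at most $C_1\ell_j$ detours of level $j$. Therefore
\[
D\le\sum_{j<k}C_1\ell_j\Big(1+\frac{2m}{L_j\ell_j}\Big)\le2C_1\ell_{k-1}+\frac{4C_1}L\,m .
\]
Since $L\ge\Gamma C_1$, this gives \eqref{det}.

\vskip.1cm
\emph{Step III. The two paths move apart.} By Lemma \ref{lemma:par}, $\Lambda_i^\sg$ does not decrease along the path, except possibly at the detours and at the last step. Each of these steps loses at most $B$. By \eqref{det},
\[
\Lambda_i^\sg(q_m)-\Lambda_i^\sg(q_0)\ge-B\ell_k-\frac{\lambda\alpha}2\,m .
\]
The time decreases by at least $\alpha m$ along the path. By \eqref{Z}, $Z_i$ therefore decreases by at least $\lambda\alpha m-B$. Writing $x_0$ and $x_m$ for the sites of $q_0$ and $q_m$, we obtain
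\[
\sg\big(g_i(x_m)-g_i(x_0)\big)\ge\frac{\lambda\alpha}2\,m-2B\ell_k .
\]
Let $q^\pm$ be the end points of the paths for the two signs, and let $m^\pm$ be their lengths. We add the two inequalities and use $|g_i(x)-g_i(y)|\le B\,\mathrm{dist}(x,y)$. This gives
\[
\frac{\lambda\alpha}2\,(m^++m^-)\le B\rho(q^+,q^-)+4B\ell_k .
\]
Since $\rho(q,q^+)\le m^+$, it follows that for every $J\ge1$
\begin{equation}\label{key}
\rho(q^+,q^-)\le J\ell_k\quad\Longrightarrow\quad\rho(q,q^+)\le\Gamma J\ell_k .
\end{equation}

\emph{Step IV. The two stages.} Let $q$ be heavy and of type 1. Its paths remain of type 1, so $q^\pm\in S$. By Step I, and by \eqref{key} with $J=1$, the point $q$ is within distance $(\Gamma+1)\ell_k$ of every point of $S$.

Now let $q$ be heavy and of type 2. Each of $q^\pm$ is either in $S$ or heavy of type 1. In both cases it is within $(\Gamma+1)\ell_k$ of every point of $S$. By \eqref{key} with $J=2\Gamma+2$, the point $q$ is within
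\[
\Gamma(2\Gamma+2)\ell_k+(\Gamma+1)\ell_k=C_0\ell_k
\]
of every point of $S$. Since $p$ itself is heavy, the Proposition follows. \qed

\begin{coro}\label{coro:bad}
If $n_0$ is large enough and $n\ge n_0$, then in both cases (P) and (S), for all $x$ and $t$,
\[
\p\big\{\B\cap(\{x\}\times[t-T,t])\ne\emptyset\big\}\le\delta .
\]
\end{coro}

{\bf Proof.} On this event, by Proposition \ref{prop:erosion}, some $E_k$ has a point within distance $C_0\ell_k+1\le\ell_{k+1}$ of $(x,t)$. By Lemma \ref{lemma:sparse}, the probability is at most $\sum_{k\ge0}\exp(-\delta^2n2^k)$. \qed

\section{Behavior outside the coexistence region}\label{section:outside}

{\bf Proof of Theorem \ref{thm:uni}.} Let $\si^+_t\ge\si^-_t$ be the processes started at time $0$ from all spins $+1$ and all spins $-1$, with the same rings. Let $\psi(t):=\p\{\si_t^+(0)\ne\si_t^-(0)\}$. It suffices to show that $\psi(k\tau)\to0$.

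In case (ii) we have $|u+h|\ge A-1$ for all $u\in[-1,1]$, and the mean difference of the two local fields is $2\psi$. By \eqref{rule},
\[
\psi'\le-\psi+\frac{\beta}{\cosh^2\{\beta(A-1)\}}\,\psi ,
\]
and $\psi$ decays exponentially.

In case (i), consider the half period $[k\tau,(k+1)\tau]$, during which the field is a nonzero constant. Let $F$ be the event that the two processes restarted at time $k\tau$ from the two constant configurations disagree at the origin at time $(k+1)\tau$. By \eqref{mix}, $\p(F)\le Ce^{-\gamma\tau}$.

Let $\mathcal D$ consist of the origin and of the sites reached from it by going backward through this half period along chains of rings, with steps in $\N$. The spin at the origin at time $(k+1)\tau$ is determined by the rings of the half period and by the spins in $\mathcal D$ at time $k\tau$. A chain of $j$ rings exists with probability at most $(n\tau)^j/j!$, so $\E|\mathcal D|^2\le C(1+\tau)^{2d}$.

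If $\si^+$ and $\si^-$ disagree at the origin at time $(k+1)\tau$, then $F$ occurs, by monotonicity, and they disagree somewhere in $\mathcal D$ at time $k\tau$. The pair $(F,\mathcal D)$ is independent of the configurations at time $k\tau$. Hence
\[
\psi((k+1)\tau)\le\psi(k\tau)\,\E\big[|\mathcal D|\,\mathbf 1_F\big]\le C(1+\tau)^de^{-\gamma\tau/2}\,\psi(k\tau).
\]
The constants do not depend on $\tau$, so the factor is less than $1$ for large $\tau$. \qed

\vskip.3cm
{\bf Proof of Theorem \ref{thm:shift}.} For a unit vector $e$, let $\N_e:=\{v\in\N:v\cdot e\le-\kappa R\}$. The assumption on $A$ reads $\theta<(1-a)/4$. So we can fix $\kappa\in(0,1)$ and $\delta\le\min\{\eta/4,1\}$ such that, for large $R$ and all $e$,
\begin{equation}\label{half}
\frac{|\N_e|}n\cdot\frac{1-a}2\ge\theta+3\delta .
\end{equation}
With this $\delta$, we use $\alpha$, $T$, $\beta_0$ and the notions of reliable site and bad point from Section \ref{section:local}. The bound \eqref{rel} and Lemma \ref{lemma:thr} do not rely on the front condition. We start the process at time $0$ from a Bernoulli measure with a positive density of plus spins. Each ring at a negative time is given the initial spin of its site as its outcome.

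Fix an integer $H\ge d/\kappa+\sqrt d$, and $P\in2\tau\mathbb N$ with $P\ge(4H/\kappa+2)T$. Let $z_i:=2iHR\,e_1$, and let $|\cdot|$ be the Euclidean norm. For $i+j$ even and $j\ge0$, we say that the block $(i,j)$ is
\begin{itemize}
\item \emph{clean} if there is no bad point of type 1 with $|x-z_i|\le HR$ and $jP-T\le t<jP$;
\item \emph{open} if the following holds for every ring $(x,t)$ with $|x-z_i|\le3HR$ and $t\in I_+\cap[jP,(j+1)P]$. At least $(\theta+\delta)n$ sites of $x+\N_e$ are reliable at time $t$ and have their last ring in $I_+$, where $e$ is the direction of $x-z_i$ (and $e=e_1$ if $x=z_i$).
\end{itemize}
The last ring of a site falls in $I_+$ with probability $(1+m_0(t))/2\ge(1-a)/2$. By \eqref{half}, \eqref{rel}, \eqref{Hoe} and \eqref{Mecke}, a block is open with probability at least $1-CR^de^{-2\delta^2n}$, which tends to $1$ as $R\to\infty$. These events have a range of dependence which is bounded uniformly in $R$, and they are independent of the initial condition.

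In an open block, Lemma \ref{lemma:thr} shows that each bad point $(x,t)$ of type 1 has a predecessor of type 1 in $(x+\N_e)\times[t-T,t-\alpha]$. If $r:=|x-z_i|\ge dR/\kappa$ and $v\in\N_e$, then
\[
|x+v-z_i|^2\le r^2-2\kappa Rr+dR^2\le(r-\kappa R/2)^2 .
\]
If $r<dR/\kappa$, the predecessor is within $HR$ of $z_i$. So a chain of predecessors which starts within $3HR$ of $z_i$ enters the ball of radius $HR$ in at most $4H/\kappa+1$ steps, and remains there while its time is at least $jP$. If the block is also clean, such a chain cannot be inside that ball when it first reaches a time before $jP$. By the choice of $P$, a clean and open block $(i,j)$ therefore has two properties. The blocks $(i\pm1,j+1)$ are clean, and there is no bad point of type 1 at the site $z_i$ during $[jP-T,(j+1)P]$.

A block $(i,0)$ is clean if its ball contains only plus spins at time $0$. These events are independent and have the same positive probability. By the comparison with oriented percolation recalled in the Appendix, if $R$ is large then for all large $j$ a block $(i,j)$ is clean and open with probability at least $1-\delta$.

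By translation invariance and \eqref{rel}, for large $t$ the probability that $\si_t(x)=-1$ and that the last ring at $x$ is in $I_+$ is then at most $2\delta$. By \eqref{m0},
\[
\E\,\si_t(x)\ge m_0(t)-4\delta\qquad\text{for large }t .
\]
Every periodic state dominates at time $0$ a Bernoulli measure with positive density, because a small enough mark forces the outcome $+1$. By monotonicity and periodicity, $\nu_t(\si(x))\ge m_0(t)-\eta$ for all $t$. The upper bound follows from the symmetry of the field. \qed

\section{Conclusion of the proof of the main result}\label{section:concl}

{\bf Proof of Theorem \ref{thm:crit}.} Consider case (P). If $\si_t(0)=-1$, then either the origin is not reliable at time $t$, or its last ring is a point of $\B$ in $[t-T,t]$. By \eqref{rel} and Corollary \ref{coro:bad}, this has probability at most $2\delta$, uniformly in $t$. Hence $\nu^+_t(\si(0))\ge1-4\delta$.

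The process $-\si_{t+\tau}$ is the Glauber process in the field $\tilde h(t):=-h(t+\tau)$. This field also satisfies \eqref{close}, because $-h_{A,\tau}(t+\tau)=h_{A,\tau}(t)$. Applying the previous bound to $\tilde h$, we get $\nu_t^-(\si(0))\le-1+4\delta$.

Consider now case (S), with $t_0=0$. The same argument shows that, with probability at least $1-2\delta$, the spin at the origin is not $-1$ while its last ring is in $I_+$. The process $-\si_{t+\tau}$ is again of the form (S), with field $\tilde h$ and $t_0=-\tau$. So, with probability at least $1-2\delta$, the spin is not $+1$ while its last ring is in $I_-$. Thus $\si_t(0)$ equals the sign of $h_{A,\tau}$ at its last ring, with probability at least $1-4\delta$. By \eqref{m0} this sign has mean $m_0(t)$, and therefore
\[
|\E\,\si_t(0)-m_0(t)|\le8\delta\qquad\text{for all }t\ge0 .
\]
Let $\nu^0_0$ be a weak limit point of the Ces\`aro averages of the laws of $\si_{2k\tau}$. By the Feller property it generates a translation invariant periodic state $\nu^0$, which obeys the same bound. Since $8\delta\le\eta$, \eqref{three} is proved. If $h(t+\tau)=-h(t)$, averaging $\nu^0$ with its image under the symmetry makes it exactly symmetric and preserves the bound. \qed

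\vskip.3cm
{\bf Proof of Theorems \ref{thm:nn} and \ref{thm:kac}.} We have $n=2d$ for the nearest neighbor model and $n=(2R+1)^d-1$ for the Kac model. In Propositions \ref{prop:nn} and \ref{prop:kac} the constants $\delta,c,M$ stay fixed as $d\to\infty$ and as $R\to\infty$ respectively. Theorem \ref{thm:crit} therefore applies as soon as $d$, respectively $R$, is large enough. \qed

\appendix
\section{Appendix}

We state here the known results used in the proofs.

\paragraph{Hoeffding's inequality.} If $N$ is the average of $n$ independent random variables with values in $[0,1]$, then
\begin{equation}\label{Hoe}
\p\{N-\E N\ge\delta\}\le e^{-2\delta^2n},\qquad \p\{N-\E N\le-\delta\}\le e^{-2\delta^2n}.
\end{equation}

\paragraph{The Mecke formula.} For a Poisson process $\omega$ with intensity $\mu$ and any measurable $f\ge0$,
\begin{equation}\label{Mecke}
\E\sum_{p\in\omega}f(p,\omega)=\int\E\,f(p,\omega\cup\{p\})\,\mu(dp),
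\end{equation}
see \cite[Theorem 4.1]{LP}. We apply it to the marked rings.

\paragraph{Relaxation in a constant field.} A finite range ferromagnetic Ising model on $\Z^d$ in a nonzero field has the exponential weak mixing property, at every temperature \cite{Ot}. For attractive finite range Glauber dynamics, this property implies exponential convergence to equilibrium in infinite volume, uniformly in the initial condition \cite[Theorem 3.1]{MO}. In the notation of Section \ref{section:outside}, for a constant field $h\ne0$ there are thus $C,\gamma>0$ such that
\begin{equation}\label{mix}
\p\{\si^+_t(0)\ne\si_t^-(0)\}\le Ce^{-\gamma t}\qquad\text{for all }t\ge0 .
\end{equation}

\paragraph{Comparison with oriented percolation.} Consider a field of open sites on $\{(i,j):i+j\text{ even},\ j\ge0\}$ with a given finite range of dependence. If each site is open with probability close enough to $1$, the field dominates an independent one with a parameter $p$ as close to $1$ as we wish \cite{LSS}. Start independent oriented percolation, with steps $(i,j)\to(i\pm1,j+1)$, from a Bernoulli set of positive density at $j=0$. The probability that $(i,j)$ is open and is reached by an open path converges, as $j\to\infty$, to the percolation probability, which tends to $1$ as $p\to1$ \cite{Du}.

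\end{document}
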